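\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\SO}{{\mathscr O}}
\newcommand{\tN}{{\widetilde{\mathcal N}}}
\newcommand{\fg}{{\mathfrak g}}
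\newcommand{\fs}{{\mathfrak s}}
\newcommand{\DO}{{\mathbb O}}
\newcommand{\DF}{{\mathbb F}}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lgl}{\langle}
\newcommand{\rgl}{\rangle}

\begin{document}

\title[]{Quasi-polynomial growth of tilting modules in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group of rank $r$ over a field whose characteristic exceeds the Coxeter number. We show that the indecomposable tilting module with highest weight $\lambda$ has dimension at most $\exp(c(\log|\lambda|)^{r+1})$. The same bound holds for the whole minimal tilting complex of the simple module $L(\lambda)$. Hence, for partitions with a fixed number $N<p$ of rows, the decomposition numbers of the symmetric groups grow at most quasi-polynomially and can be computed in quasi-polynomial time. Exponential growth, which the billiards conjecture of Lusztig and Williamson predicts, does not occur in any rank.
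\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Steinberg's tensor product theorem
$$
L(\lambda_0+p\lambda_1)\cong L(\lambda_0)\otimes L(\lambda_1)^{[1]}\qquad(\lambda_0\text{ restricted})
$$
produces all simple $G$-modules from finitely many. Tensoring with Frobenius twists also makes the modular category $\mathcal O$ periodic, so that each finite subquotient of it can be moved far away from the walls of the dominant chamber \cite{F} (see also \cite{A}). In that region the indecomposable tilting modules $T(\lambda)$ obey a similar rule: $T(\lambda)\otimes T(\mu)^{[1]}$ is tilting as soon as $\lambda-(p-1)\rho$ is dominant \cite{D}.

Near the walls there is no such rule, and this is where the main open problem about tilting modules lies. Their characters are given by $p$-Kazhdan--Lusztig polynomials (see \cite{RW} and the survey \cite{AR2}), but this does not even tell us how large they are. As $T(\lambda)$ is a summand of a tensor product of fundamental tilting modules, its dimension is at most exponential in $\lambda$. We know of no better published bound for general $G$. On the basis of extensive computations, Lusztig and Williamson \cite{LW} proposed a conjecture for $\SL_3$ which implies that the growth really is exponential. (Jensen \cite{Je} later proposed a correction of their combinatorial rule.)

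We show that tilting modules are much smaller. Denote by $h$ the Coxeter number and by $r$ the rank of $G$, and set $|\lambda|=\sum_{\alpha>0}|\lgl\lambda,\alpha^\vee\rgl|$.

\begin{Th}
Suppose that $p>h$. There is a constant $c=c(G,p)$ such that for all $n\ge2$ and all dominant weights $\lambda$ with $|\lambda|\le n$ we have
$$
\dim T(\lambda)\le\exp\bigl(c(\log n)^{r+1}\bigr).
$$
Moreover, $L(\lambda)$ is quasi-isomorphic to a bounded complex of tilting modules whose total dimension satisfies the same bound. For $G=\SL_N$ the exponent $r+1$ can be replaced by $\lfloor N/2\rfloor+1$.
\end{Th}

The second statement is the one that allows an induction. It is sharp for $\SL_2$, so it cannot be improved to a polynomial bound (Remark \ref{rem-sharp}). For $p>N$ we deduce that Specht modules with at most $N$ rows have quasi-polynomial length, and that their composition factors can be found in quasi-polynomial time (Corollary \ref{cor-Specht}). We do not know whether $\dim T(\lambda)$ itself is polynomially bounded, and we do not treat $p\le h$.

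By Steinberg's theorem it is enough to resolve the modules $V^{[1]}$. We regard them as coherent sheaves on the Springer resolution and estimate their minimal tilting complexes along one nilpotent orbit at a time. A non-zero orbit contributes a factor that is governed by its reductive centralizer, which has smaller rank. The zero orbit contributes the corresponding quantity for $G$ itself. It does so only once, and for weights that have shrunk by the factor $p-h+1\ge2$.

The closest earlier work is that of Achar and Hardesty \cite{AH1,AH2}, who described the $G_1$-cohomology of tilting modules orbit by orbit. It builds on \cite{AR1,AHR} and on Bezrukavnikov's work \cite{Be} in the quantum case. These results and the tilting bundle of \cite{BM} are our input, and we state them in Section \ref{subsec-input}. Section \ref{sec-size} adapts the ``window'' categories of \cite{HL,BFK}. Minimal tilting complexes were studied systematically in \cite{Gr}. What is new here are the estimates in Sections \ref{sec-size}--\ref{sec-growth}.

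\section{Minimal complexes}

Throughout we assume $p>h$. The letter $c$ denotes a positive constant that depends only on $G$ and $p$ and may change from one occurrence to the next, and $n\ge 2$.

An object of a triangulated category is {\em built from} $X_1,\dots,X_m$ if it is an iterated extension of these objects, each used once. If it is built from summands of the $X_i$, then it is a summand of an object built from the $X_i$. We write $\lgl\CP\rgl$ for the thick subcategory generated by $\CP$. All our categories and functors have natural dg enhancements.

\subsection{Presilting subcategories}

Let $\CP$ be a Krull--Schmidt full additive subcategory of a triangulated category. It is {\em presilting} if $\Hom(P,P'[i])=0$ for all $P,P'\in\CP$ and $i>0$. It is {\em silting} if, in addition, $\lgl\CP\rgl$ is the whole category.

Suppose that $\CP$ is presilting. Then each $X\in\lgl\CP\rgl$ is a twisted complex of objects of $\CP$, and forgetting the higher differentials defines an exact functor $\lgl\CP\rgl\to K^b(\CP)$, the weight complex functor \cite{Bo,So}. By Gaussian elimination we can assume that the differentials $P^t\to P^{t+1}$ lie in the radical of $\CP$. The terms $P^t$ are then unique up to isomorphism, and we set
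$$
\bm(X)=\bigoplus_t P^t[-t].
$$
The terms in degrees $\ge t$ and $<t$ define the {\em minimal truncations} $X_t$ and $X'_t$. There are triangles
\begin{equation}\label{eq-trunc}
X_t\to X\to X'_t\to,\qquad X_{t+1}\to X_t\to P^t[-t]\to,
\end{equation}
and $\bm(X)\cong\bm(X_t)\oplus\bm(X'_t)$. We call a morphism in $\lgl\CP\rgl$ {\em radical} if it becomes zero in $K^b(\CP/\rad)$. Radical morphisms form an ideal.

\begin{lemma}\label{lemma-min}
\begin{enumerate}
\item If $X$ is a summand of an object built from $X_1,\dots,X_m\in\lgl\CP\rgl$, then $\bm(X)$ is a summand of $\bigoplus_i\bm(X_i)$.
\item A morphism $f\colon X\to Y$ is radical if and only if $\bm(\operatorname{cone}f)\cong\bm(Y)\oplus\bm(X)[1]$.
\item An exact functor that maps $\CP$ into a presilting subcategory $\CP'$, and $\rad\CP$ into $\rad\CP'$, commutes with $\bm$. The second condition holds if the functor is full on $\CP$.
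\item Let $\CP_0\subset\CP$ be closed under sums and summands. The quotient functor $\lgl\CP\rgl\to\lgl\CP\rgl/\lgl\CP_0\rgl$ is full on $\CP$, and the image of $\CP$ is silting.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $K^b(\CP/\rad)$ consists of the graded objects in a semisimple category, and $X$ and $\bm(X)$ have the same image in it. So (1) and (2) follow from the long exact sequence. The functor in (3) preserves minimal twisted complexes. Part (4) is contained in \cite[Proposition 8.1.1]{Bo}.
\end{proof}

\subsection{Tilting complexes}

Let $H$ be a possibly disconnected reductive group. Assume that $p$ does not divide $|H/H^\circ|$ and exceeds the Coxeter numbers of the simple factors. Call an $H$-module tilting if its restriction to $H^\circ$ is. The tilting modules form a silting subcategory of $D^b(\Rep H)$ that is closed under tensor products and duals \cite[Chapter II.E]{J1}. For a module $V$ let $|V|$ be the maximum of $|\mu|$ over its weights $\mu$. We set
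$$
\|V\|=\dim\bm(V),\qquad g_H(n)=\max\{\|V\|\mid V\text{ simple},\ |V|\le n\}.
$$
By Lemma \ref{lemma-min} we have $\|V\otimes V'\|\le\|V\|\,\|V'\|$. A simple $H$-module is a summand of a module induced from a simple $H^\circ$-module, and the latter is an outer tensor product. Hence
\begin{equation}\label{eq-factors}
g_H(n)\le|H/H^\circ|\prod_i g_{G_i}(n),
\end{equation}
where the $G_i$ are the simply connected covers of the simple factors of $H^\circ$.

\begin{lemma}\label{lemma-amplitude}
The terms of $\bm(L(\lambda))$ are sums of modules $T(\mu)$ with $\mu\le\lambda$, and $T(\lambda)$ occurs. They lie in degrees $t$ with $|t|\le|\lambda|/p+c$.
\end{lemma}

\begin{proof}
The module $L(\lambda)$ is built from $T(\lambda)$ and objects $L(\mu)[\pm1]$ with $\mu\ne\lambda$ strongly linked to $\lambda$. This gives the first statement. If $\lambda$ is $p$-regular, the number $\sum_{\alpha>0}\lfloor\lgl\lambda+\rho,\alpha^\vee\rgl/p\rfloor$ drops strictly from $\lambda$ to $\mu$ \cite[II.6.6]{J1}, so by induction it bounds $|t|$. The other simple modules are obtained from regular ones by translation onto a wall \cite[II.7.15]{J1}, which is exact and preserves tilting modules.
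\end{proof}

\section{The Springer resolution}

\subsection{Gradings}

Let $\fg=\Lie G$, let $\CN\subset\fg$ be the nilpotent cone, and let $\pi\colon\tN\to\CN$ be the Springer resolution. We identify $G$ with its Frobenius twist. Set $\bG=G\times\Gm$, where $t\in\Gm$ acts on $\fg$ by $t^{-2}$, so that linear functions have degree $2$. We write $M(1)_j=M_{j+1}$ and $X\{1\}=X(-1)[1]$.

The cohomology $H(K)$ of a complex $K$ of graded vector spaces is bigraded. In bidegree $(i,j)$ we call $i$ the cohomological degree, $j$ the {\em internal degree} and $i+j$ the {\em total degree}. We write $B\preccurlyeq B'$ if $\dim B\le\dim B'$ in every bidegree.

By an {\em open set} we always mean the complement in $\fg$ of a closed $G$-stable subset of $\CN$. For an open set $U$ we define
$$
\CC(U)=D^b\Coh^{\bG}(U),\qquad \CD(U)=D^b\Coh^{\bG}(\pi^{-1}(U\cap\CN)),\qquad\CD=\CD(\fg).
$$
Restriction to a smaller open set is the Verdier quotient by the objects supported on the complement \cite{AB}. A {\em step} is a decomposition $U'=U\sqcup\DO$, where $U$ and $U'$ are open sets and $\DO$ is a nilpotent orbit. Finitely many steps lead from $\fg\setminus\CN$ to $\fg$.

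For $X,Y\in\CD$ we set $\CH(X,Y)=R\pi_\ast R\mathcal Hom(X,Y)$. We view this as a complex on $\CN$ or on $\fg$.

\subsection{Centralizers and slices}\label{subsec-slice}

The following facts can be found in \cite{J2}. Fix $e$ in an orbit $\DO$ and an associated cocharacter $\varphi$, with grading $\fg=\bigoplus\fg_i$. The map $\operatorname{ad}e\colon\fg_i\to\fg_{i+2}$ is injective for $i\le-1$ and surjective for $i\ge-1$. The common centralizer $C$ of $e$ and $\varphi$ is reductive, and its rank is less than $r$ if $e\ne0$. The stabilizer of $e$ in $\bG$ is
$$
Z=(C\times\Gm)\ltimes U_e,
$$
where $U_e$ is connected and unipotent and $\Gm$ is embedded by $t\mapsto(\varphi(t),t)$. Whenever we work at $e$, internal degrees refer to this copy of $\Gm$. The prime factors of $|C/C^\circ|$ are at most $h$.

The augmentation ideal of $k[U_e]$ lives in negative degrees. So in any $Z$-module $V$ the subspaces $V_{>j}$ are submodules, and
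\begin{equation}\label{eq-vanish}
H^\ast(Z,V)=0\quad\text{if $V$ lives in negative degrees.}
\end{equation}
We write $V_\DO$ for the corresponding vector bundle on $\DO=\bG/Z$, and also for its direct image in an open set in which $\DO$ is closed.

\begin{lemma}
The simple factors of $C^\circ$ have Coxeter number at most $h$. The subspace $[e,\fg]$ has a graded $C$-stable complement $\fs\subset\fg_{\le0}$.
\end{lemma}

\begin{proof}
By the Bala--Carter classification, a maximal torus of $C$ is the connected centre of a Levi subgroup. Its weights on each $\fg_i$, and hence on $\Lie C=\ker(\fg_0\to\fg_2)$, are the same as for the corresponding complex orbit. So are the coroots of $C$, because its reflections are induced by the Weyl group of $G$ and hence are orthogonal.

Over $\mathbb C$, the sum $2\rho_C^\vee$ of the positive coroots is the neutral element of an $\mathfrak{sl}_2$-triple in $\fg_0$. Let $x$ be the nilpositive element. Considering heights of roots shows that $(\operatorname{ad}x)^{2h-1}$ vanishes on $\fg$, and that $(\operatorname{ad}x)^{h-1}$ vanishes on $\fg_i$ for $i\ne0$. The former gives the first claim. The latter gives $\lgl\mu,2\rho_C^\vee\rgl\le h-2$ for all weights $\mu$ of such a $\fg_i$.

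Over $k$, the dominant weights of $\fg_i$ for $i\ne0$ therefore lie in the closed lowest alcove. So $\fg_i$ is a semisimple tilting $C^\circ$-module (cf.\ \cite{Se}), and $\fg_{i-2}\to\fg_i$ splits for $i<0$. The cokernel of $\fg_{-2}\to\fg_0$ is $(\Lie C)^\ast$, which is tilting by the first claim. So this map splits as well. Finally we average over $C/C^\circ$.
\end{proof}

The {\em slice} $S=e+\fs$ is stable under $C\times\Gm$. The map $G\times S\to\fg$ is smooth, and $S$ meets $\DO$ transversally in the single point $e$. For a step $U'=U\sqcup\DO$ we have $S\setminus\{e\}\subset U$. The coordinates on $S$ have degrees $\ge2$, and we let $\eta$ be the sum of these degrees. For $e=0$ we have $S=\fg$ and $C=G$.

\subsection{Three known theorems}\label{subsec-input}

Let $\Rep_0G$ be the extended principal block, that is, the sum of the blocks of the dominant weights congruent to some $w\cdot0$ modulo $p$.

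\begin{theorem}[\cite{AR1,AHR}]\label{thm-Phi}
There are an exact functor $\Phi\colon\CD\to D^b(\Rep_0G)$ and a silting subcategory $\CT\subset\CD$, the exotic parity objects, with the following properties.
\begin{enumerate}
\item We have $\Phi(\SO_\tN)=k$, and naturally $\Phi(V\otimes X)\cong V^{[1]}\otimes\Phi X$ and $\Phi(X\{1\})\cong\Phi X$. The map $\bigoplus_a\Hom(X,Y\{a\})\to\Hom(\Phi X,\Phi Y)$ is bijective.
\item $\Phi$ induces a bijection between the indecomposable objects of $\CT$, up to $\{\pm1\}$, and the indecomposable tilting modules in $\Rep_0G$.
\item $\CT$ is generated from $\SO_\tN$ by sums, summands, $\{\pm1\}$ and a finite set of functors $\Theta$ (the wall crossing functors and the braid functors of length zero). Up to $\{\pm1\}$ this set is closed under taking adjoints. Each $\Theta$ is a composition of shifts, twists by line bundles, and inverse and direct images along equivariant proper morphisms over $\CN$.
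\end{enumerate}
\end{theorem}

The functor $\Phi$ is conservative by (1), so it commutes with $\bm$ by (2) and Lemma \ref{lemma-min}(3). Applying (1) to the finite dimensional submodules of $k[G]$ gives an isomorphism of $G$-modules
\begin{equation}\label{eq-G1}
\bigoplus_{i+j=s}H^i(\CN,\CH(X,Y))_j\cong\Ext^s_{G_1}(\Phi X,\Phi Y)^{[-1]}.
\end{equation}

\begin{theorem}[\cite{AH1,AH2}]\label{thm-AH}
There is a silting subcategory $\CS\subset D^b\Coh^\bG(\CN)$ that is stable under $\{\pm1\}$ and contains $R\pi_\ast\CT$. Up to $\{\pm1\}$, its indecomposable objects $\CS(\DO,T)$ are parametrized by the pairs of an orbit $\DO$ and an indecomposable tilting module $T$ for its group $C$. The object $\CS(\DO,T)$ is supported on $\overline\DO$. Away from $\overline\DO\setminus\DO$ it is isomorphic, up to $\{\pm1\}$, to $T_\DO$, where $Z$ acts on $T$ through $C$.
\end{theorem}

\begin{theorem}[{\cite[\S1.5]{BM}}]\label{thm-BM}
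There is a $\bG$-equivariant vector bundle $\CE$ on $\tN$ that is a tilting generator. That is, $A=\operatorname{End}(\CE)^{op}$ is a finite $k[\fg]$-algebra of finite global dimension, and $\DF=\CH(\CE,\cdot)$ is an equivalence between the bounded derived categories of coherent sheaves on $\tN$ and of finitely generated $A$-modules. The same holds equivariantly and after base change to an open set or to a slice.
\end{theorem}

For $X\in\CD$ and a slice $S$ at $e$ we define
$$
\Gamma(X)=R\Gamma(S,\DF X),\quad\Gamma^!(X)=R\Gamma_{\{e\}}(S,\DF X),\quad\Gamma^\circ(X)=R\Gamma(S\setminus\{e\},\DF X).
$$
These complexes of graded $C$-modules form a triangle $\Gamma^!\to\Gamma\to\Gamma^\circ\to$. Their cohomology is finite dimensional in each internal degree.

\subsection{Subquotients}

For a step $U'=U\sqcup\DO$ let $\CD_\DO\subset\CD(U')$ be the subcategory of objects that vanish over $U$.

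\begin{proposition}\label{prop-subquot}
\begin{enumerate}
\item For $P,P'\in\CT$ we have $\CH(P,P')\in\CS$.
\item For an open set $U$, the restriction $\CD\to\CD(U)$ is full on $\CT$, and the image $\CT(U)$ of $\CT$ is silting. All restriction functors between open sets commute with $\bm$.
\item For a step $U'=U\sqcup\DO$, the category $\CP=\CT(U')\cap\CD_\DO$ is silting in $\CD_\DO$. For $P,P'\in\CP$, the complex $\CH(P,P')$ on $U'$ is a sum of objects $T_\DO\{a\}$ with $T$ a tilting $C$-module.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functors in Theorem \ref{thm-Phi}(3) are composed of functors over $\CN$. Local adjunction and Grothendieck duality therefore give $\CH(\Theta X,Y)\cong\CH(X,\Theta'Y)$ for the right adjoint $\Theta'$. This reduces the claim to $P=\SO_\tN$, where it is part of Theorem \ref{thm-AH}.

(2) A complex supported on a closed orbit $\DO$ of an open set is built from shifts of bundles $V_\DO$ with $V$ simple, hence from shifts of bundles $T_\DO(j)$. By induction on the orbits, the complexes on $\CN$ that vanish on $U$ form the thick subcategory generated by the $\CS(\DO,T)\{a\}$ with $\DO\cap U=\emptyset$. So Lemma \ref{lemma-min}(4) applies to the restriction from $\CN$ to $U\cap\CN$. We use it for the objects $\SO_\CN=R\pi_\ast\SO_\tN$ and $\CH(P,P')$ of $\CS$. Since
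$$
\Hom_{\CD(U)}(P,P'[i])=\Hom_{U\cap\CN}(\SO_\CN,\CH(P,P')[i]),
$$
this space vanishes for $i>0$ and is a quotient of $\Hom_\CD(P,P')$ for $i=0$. Now apply Lemma \ref{lemma-min}(3).

(3) For $X\in\CD_\DO$ we have $\bm(X)|_U=\bm(X|_U)=0$. So the terms of $\bm(X)$ lie in $\CP$. The last claim follows from (1) and Theorem \ref{thm-AH} by looking at supports.
\end{proof}

\section{Complexes with small fibres}\label{sec-size}

In this section we show that the derived fibres of an equivariant complex over $U$ control its cohomology on the next punctured slice. For each orbit we fix a maximal torus of $Z$ and a norm on its character lattice. A complex of $Z$-modules has {\em size at most $n$} if its cohomology has dimension at most $n$ and weights of norm at most $n$.

\subsection{Building complexes from free ones}

\begin{lemma}\label{lemma-free}
Let $H$ be $G$ or a Borel subgroup, and let $\CF\in D^b\Coh^{H\times\Gm}(\fg)$. Then $\CF$ is built from the objects $V\otimes\SO_\fg(-j)[-i]$, where $V$ runs through the composition factors of the cohomology of the derived fibre of $\CF$ at $0$, and $(i,j)$ is the bidegree of $V$.
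\end{lemma}

\begin{proof}
Let $j$ be the lowest internal degree that occurs. The cone of $R\Gamma(\fg,\CF)_j\otimes\SO_\fg(-j)\to\CF$ has the same fibre as $\CF$, except that the part of degree $j$ is removed. The claim follows by induction and the graded Nakayama lemma.
\end{proof}

\begin{definition}
We denote by $\CA_n(U)\subset\CC(U)$ the class of summands of objects that are built from at most $n$ objects $V\otimes\SO_U(j)[i]$, where $V$ is a simple $G$-module, $|V|\le n$, $|j|\le n$, and $i$ is arbitrary.
\end{definition}

\begin{lemma}\label{lemma-bundle}
Let $U'=U\sqcup\DO$ be a step and let $V$ be a complex of $Z$-modules of size at most $n$. Then $V_\DO\in\CA_{n^c}(U')$.
\end{lemma}

\begin{proof}
Let $B_Z$ be a Borel subgroup of $Z^\circ$ and $\bB\supset B_Z$ a Borel subgroup of $\bG$. Then $V$ is a summand of $V\otimes k[Z/Z^\circ]=R\ind_{B_Z}^ZV$. The latter is built from at most $n$ shifts of complexes $R\ind_{B_Z}^Z\lambda$, where $\lambda$ is a weight of $V$. Each such $\lambda$ extends to a character of $\bB$ of norm at most $cn$.

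The natural map $f\colon\bG/B_Z\to U'\times\bG/\bB$ is proper. By the projection formula,
$$
(R\ind_{B_Z}^Z\lambda)_\DO\cong R\,\mathrm{pr}_{1\ast}\bigl(Rf_\ast\SO\otimes\SO_{\bG/\bB}(\lambda)\bigr).
$$
The complex $Rf_\ast\SO$ does not depend on $\lambda$. It extends to $\fg\times\bG/\bB$, so by Lemma \ref{lemma-free} it is built from a fixed finite list of shifted line bundles $\SO_{\bG/\bB}(\nu)$. So the displayed object is built from shifts of the corresponding complexes $R\Gamma(\bG/\bB,\SO(\lambda+\nu))\otimes\SO_{U'}$. The cohomology of these line bundles has dimension at most $n^c$ and weights of norm at most $cn$.
\end{proof}

\subsection{Extension across an orbit}

Fix a step $U'=U\sqcup\DO$. Let $\CW\subset\CC(U')$ be the triangulated subcategory of objects whose fibre at $e$ has internal degrees in $[0,\eta)$.

\begin{lemma}\label{lemma-window}
Restriction $\CW\to\CC(U)$ is an equivalence. Let $J$ be its inverse. If the fibre of $\CF\in\CC(U')$ at $e$ has size at most $n$, then each of $\CF$ and $J(\CF|_U)$ is built from the other and at most $cn$ objects $V_\DO$ with $V$ of size at most $n^c$.
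\end{lemma}

\begin{proof}
Let $\CF,\CG\in\CW$. The fibre $F$ of $\CF^\vee\otimes\CG$ has degrees $<\eta$. The local cohomology of $\CF^\vee\otimes\CG$ along $\DO$ has an exhaustive filtration whose layers are shifts of
$$
\bigl(F\otimes\det\fs\otimes(\Sym^b\fs^\ast)^\ast\bigr)_\DO,\qquad b\ge0,
$$
where we identify $\fs$ with the normal space. These live in negative degrees. By \eqref{eq-vanish}, restriction to $U$ is fully faithful on $\CW$.

Now let $\CF$ be arbitrary. Let $j$ be the lowest degree in its fibre, and let $V$ be the part of degree $j$. As $V$ is a quotient of the fibre in $D^b(\Rep Z)$, we obtain a morphism $\CF\to V_\DO$. Passing to the cocone removes the degree $j$ part of $R\Gamma(S,\CF)$ and leaves the other degrees unchanged. The fibre of $V_\DO$ is built from the $V\otimes\Lambda^b\fs^\ast[b]$, so it has degrees in $[j,j+\eta]$.

We repeat this for all $j<0$ and obtain $\CF_1$, whose fibre has degrees $\ge0$. The fibre of $\CF_1^\vee$ has degrees $\le0$. We apply the same procedure to $\CF_1^\vee$ for all $j\le-\eta$. This creates no positive degrees, so the dual of the result lies in $\CW$. It agrees with $\CF$ on $U$. This proves essential surjectivity.

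The dual of an object $V_\DO$ is again of this form. In the first round the complexes $V$ are the parts of degrees $-n\le j<0$ of $R\Gamma(S,\CF)$. Now $R\Gamma(S,\CF)$ is built from shifts of at most $n$ graded free $k[S]$-modules of rank one, equivariantly for the torus. So these parts have dimension at most $n^c$ and weights of norm at most $cn$. The same bounds then hold for the fibre of $\CF_1$, and hence in the second round.
\end{proof}

\begin{proposition}\label{prop-punctured}
Let $U'=U\sqcup\DO$ be a step, and let $\CF\in\CC(\fg)$ be supported on $\CN$. Suppose that the fibres of $\CF$ at the chosen points of all orbits in $U$ have size at most $n$. Then for all $j$ we have
$$
\dim H^\ast(S\setminus\{e\},\CF)_j\le(n+|j|)^c.
$$
\end{proposition}

\begin{proof}
We first show that $\CF|_U\in\CA_{n^c}(U)$, by induction on the number of nilpotent orbits in $U$. If there are none, then $\CF|_U=0$. Otherwise write $U=U_0\sqcup\DO_0$, and suppose that $\CF|_{U_0}\in\CA_m(U_0)$ with $m=n^c$. Let $J$ be the exact functor of Lemma \ref{lemma-window} for this step.

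A generator $V\otimes\SO(j)$ with $|V|,|j|\le m$ has a fibre of size at most $m^c$. By Lemmas \ref{lemma-window} and \ref{lemma-bundle}, $J$ sends it into $\CA_{m^c}(U)$. So $J(\CF|_{U_0})\in\CA_{m^c}(U)$, with a larger $c$. The same two lemmas now give $\CF|_U\in\CA_{n^c}(U)$.

As $S\setminus\{e\}\subset U$, it remains to prove the estimate for the generators. This is clear, since $H^\ast(S\setminus\{e\},\SO)$ is an extension of $k[S]$ and its top local cohomology, and both have polynomial growth.
\end{proof}

\section{Minimal complexes along one orbit}

In this section we fix a step $U'=U\sqcup\DO$. Let $\CD_S$ be the bounded derived category of $C\times\Gm$-equivariant coherent sheaves on $\pi^{-1}(S\cap\CN)$, and let $\res\colon\CD(U')\to\CD_S$ be the restriction. By Theorem \ref{thm-BM} we can regard the objects of $\CD_S$ as complexes of graded $C$-equivariant modules over $A\otimes_{k[\fg]}k[S]$. Then $\Gamma(X)$ is the complex underlying $\res X$. In contrast to $\CD_\DO$, the category $\CD_S$ carries an action of $\Rep(C\times\Gm)$ by tensor products.

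\subsection{Restriction to the slice}

\begin{lemma}\label{lemma-res}
The summands of sums of objects $\res P\otimes T$, with $P\in\CP$ and $T$ a tilting $C$-module, form a presilting subcategory $\CP_S\subset\CD_S$. The functor $\res$ commutes with $\bm$ on $\CD_\DO$.
\end{lemma}

\begin{proof}
Let $P,P'\in\CP$. By Proposition \ref{prop-subquot}(3) we have $\CH(P,P')\cong K_\DO$, where $K$ is a sum of shifts $T''\{a\}$ of tilting $C$-modules. Base change to $S$ gives
$$
\Hom(\res P\otimes T,\res P'\otimes T'[i])=H^i(C\times\Gm,T^\ast\otimes T'\otimes K).
$$
Only the summands with $a=0$ have $\Gm$-invariants, and tilting modules have no higher cohomology. So $\CP_S$ is presilting.

The map $\Hom(P,P')\to\Hom(\res P,\res P')$ is the restriction $H^0(Z,K)\to H^0(C\times\Gm,K)$. It is surjective, because $K$ is inflated from $C\times\Gm$. Now apply Lemma \ref{lemma-min}(3).
\end{proof}

Let $A_e$ be the fibre of $A$ at $e$. It is a finite dimensional algebra on which $Z$ acts.

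\begin{lemma}\label{lemma-M}
There is a finite dimensional $Z$-equivariant $A_e$-module $M$ with the following property. Each finite dimensional $C\times\Gm$-equivariant $A_e$-module $L$ that is semisimple over $A_e$ is an equivariant summand of $M\otimes\Hom_{A_e}(M,L)$.
\end{lemma}

\begin{proof}
Let $L_i$ be a simple $A_e$-module. The group $Z^\circ$ acts projectively on $L_i$, so a central extension of $Z^\circ$ by $\Gm$ acts linearly. The reductive quotient of this extension has the same root system as $C^\circ$. Choose a simple module $V$ for it on which the central $\Gm$ acts by $t^{-1}$, and whose highest weight is minimal in its class modulo the root lattice. The weights of $V$ form a single orbit under the Weyl group of $C^\circ$, so $p$ does not divide $\dim V$.

Now $L_i\otimes V$ is $Z^\circ$-equivariant. We induce it to $Z$ and sum over representatives for the $Z$-conjugacy classes of simple modules. The result is an equivariant module $M=\bigoplus_iL_i\otimes W_i$, where the sum runs over all simple modules. Each $\dim W_i$ is prime to $p$, because $|Z/Z^\circ|$ is.

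Write $L=\bigoplus_i L_i\otimes N_i$. The evaluation map
$$
\bigoplus_{i,i'}L_i\otimes W_i\otimes W_{i'}^\ast\otimes N_{i'}\to\bigoplus_i L_i\otimes N_i
$$
is split by the coevaluations of the $W_i$, divided by $\dim W_i$. This splitting involves no choices, so it is equivariant.
\end{proof}

By Theorem \ref{thm-BM} the module $M$ defines an object of $\CD_\DO$, which we also call $M$. We set $B=H(\Gamma(\bm(M)))$. This is a finite dimensional bigraded vector space that depends only on the step.

\begin{definition}
Let $N$ be a bigraded $C$-module that is finite dimensional in each internal degree. We set
$$
\Sigma(N)=B\otimes\bigoplus_W\bm(W),
$$
where $W$ runs through the composition factors of $M^\ast\otimes N$, with multiplicities. Here $W$ is placed in its bidegree, and $\bm(W)$ is formed with tilting $C$-modules.
\end{definition}

The part of $\Sigma(N)$ in internal degree $j$ depends only on the parts of $N$ in internal degrees $j'$ with $|j'-j|\le c$.

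\begin{proposition}\label{prop-orbit}
For $X\in\CD_\DO$ we have $H(\Gamma(\bm(X)))\preccurlyeq\Sigma(H(\Gamma(X)))$.
\end{proposition}

\begin{proof}
The object $\res X$ is built from the layers $L$ of the radical filtrations of its cohomology modules, each placed in its cohomological degree. These layers are equivariant semisimple $A_e$-modules. By Lemma \ref{lemma-M}, $L$ is a summand of an object built from the $M\otimes W$, where $W$ runs through the composition factors of $\Hom_{A_e}(M,L)\subset M^\ast\otimes L$.

In turn, $M\otimes W$ is built from the tensor products of the terms of $\res\bm(M)$ with the terms of $\bm(W)$. These are shifts of objects of $\CP_S$. By Lemmas \ref{lemma-res} and \ref{lemma-min}(1), the object $\res\bm(X)=\bm(\res X)$ is a summand of $\bigoplus_W\res\bm(M)\otimes\bm(W)$. Now take cohomology.
\end{proof}

\subsection{Minimal truncations}

The next proposition bounds a minimal truncation on the slice in terms of its restriction to $U$.

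\begin{proposition}\label{prop-key}
Let $X\in\CD$, and let $Y=X_t$ and $Y'=X'_t$ be minimal truncations. There is a complex $E$ of graded $C$-modules with the following properties.
\begin{enumerate}
\item $E$ is built from $\Gamma(Y)$ and $\Gamma^!(Y')$.
\item $E$ is built from $\Gamma^!(X)$ and $\Gamma^\circ(Y)$.
\item $H(\Gamma(Y))\preccurlyeq\Sigma(H(E))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta\colon Y'[-1]\to Y$ be the connecting morphism, and let $E$ be the cone of the composition
$$
\Gamma^!(Y'[-1])\xrightarrow{\ \delta\ }\Gamma^!(Y)\to\Gamma(Y).
$$
Then (1) is clear, and (2) is the octahedral axiom.

For (3) we work over $U'$. Let $\CI$ be the ideal of $\DO$ in $U'$ and let $a>0$. The sheaf $Q=\SO_{U'}/\CI^a$ is a perfect complex, and we have morphisms $Q^\vee\to\SO_{U'}\to Q$. Tensoring their pullbacks with $Y'[-1]$ and $Y$ gives a morphism
$$
f\colon Y'[-1]\otimes Q^\vee\to Y'[-1]\xrightarrow{\ \delta\ }Y\to Y\otimes Q
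$$
between objects of $\CD_\DO$.

By Proposition \ref{prop-subquot}(2), the isomorphism $\bm(X)\cong\bm(Y)\oplus\bm(Y')$ persists over $U'$. So $\delta$ is radical in $\CD(U')$ by Lemma \ref{lemma-min}(2), and hence so is $f$. By the same lemma, $\bm(Y\otimes Q)$ is a summand of $\bm(\operatorname{cone}f)$. Proposition \ref{prop-orbit} gives
$$
H(\Gamma(Y\otimes Q))\preccurlyeq H(\Gamma(\bm(Y\otimes Q)))\preccurlyeq\Sigma\bigl(H(\Gamma(\operatorname{cone}f))\bigr).
$$

On $S$ the sheaf $Q$ is the quotient of $k[S]$ by the $a$-th power of the ideal of $e$, and $k[S]$ is positively graded. So in any given finite set of internal degrees, the maps
$$
\Gamma(Y)\to\Gamma(Y\otimes Q),\qquad\Gamma(Y'\otimes Q^\vee)\to\Gamma^!(Y')
$$
are quasi-isomorphisms for $a\gg0$. In those degrees $\Gamma(\operatorname{cone}f)$ agrees with $E$. Each internal degree of $\Sigma$ involves only finitely many internal degrees, so (3) follows.
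\end{proof}

\section{The growth estimate}\label{sec-growth}

Suppose that $d\ge1$ is such that
\begin{equation}\label{eq-hyp}
g_C(n)\le\exp(c(\log n)^d)\quad\text{for the groups $C$ of all non-zero orbits.}
\end{equation}
We write $q(n)$ for any function of the form $\exp(c(\log n)^d)$. Then $n^c$, $q(cn)$ and $q(n)^c$ are all bounded by functions of this form.

Let $V$ be a simple $G$-module with $|V|\le n$, and set $X=V\otimes\SO_\tN$. Then $\Phi X=V^{[1]}$. Let $P^t$ be the terms of $\bm(X)$. By Lemma \ref{lemma-amplitude} they vanish unless $|t|\le cn$. We fix $t$ in this range and set $Y=X_t$ and $Y'=X'_t$. All constants below are independent of $V$ and $t$.

\subsection{Bounds on weights and degrees}

\begin{lemma}\label{lemma-apriori}
The complexes $\DF Y$ and $\DF Y'$ on $\fg$ are built from objects $V'\otimes\SO_\fg(-j)[-i]$ with
$$
|V'|\le n+c,\qquad|i|,|j|\le cn.
$$
For $\DF Y$ we have in addition $i+j\ge t-c$, and for $\DF Y'$ we have $i+j\le t+c$.
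\end{lemma}

\begin{proof}
By Lemma \ref{lemma-free} we have to bound the weights and bidegrees of the fibres at $0$. The fibre of $\DF Y$ is $\CH(\CE_0,Y)$, where $\CE_0$ is the tensor product of $\CE$ with the dual of the Koszul complex of $0\in\fg$. By \eqref{eq-G1} its cohomology, graded by total degree, is $\Ext^\ast_{G_1}(\Phi\CE_0,\Phi Y)^{[-1]}$.

The space $\Ext^\ast_{G_1}(\Phi\CE_0,\cdot)$ is finite dimensional on the image of $\Phi$, and hence on all of $D^b(\Rep_0G)$. By Lemma \ref{lemma-amplitude}, the composition factors of the $\Phi P^s$ are of the form $L(\lambda_0)\otimes L(\lambda_1)^{[1]}$ with $\lambda_0$ restricted and $|\lambda_1|\le n$. There are finitely many $\lambda_0$, and $L(\lambda_1)$ can be pulled out of $\Ext_{G_1}$. So $P^s[-s]$ contributes only modules with $|V'|\le n+c$, in total degrees within $c$ of $s$. It remains to bound $i$.

The module $V$ lies in the thick subcategory generated by the tensor products of at most $n$ fundamental tilting modules. For each fundamental tilting module $T$, the object $T\otimes\SO_\tN$ lies in the thick subcategory generated by finitely many objects $\Theta_1\cdots\Theta_b\SO_\tN(j)$. The functors $\Theta$ commute with tensoring by $G$-modules. By induction, $X$ lies in the thick subcategory generated by the objects $\Theta_1\cdots\Theta_b\SO_\tN(j)$ with $b,|j|\le cn$.

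By Lemma \ref{lemma-min}(1), each indecomposable summand of $P^s$ is therefore a summand of some $\Theta_1\cdots\Theta_b\SO_\tN\{a\}$ with $b,|a|\le cn$. Each $\Theta$ has finite cohomological amplitude. So the cohomology sheaves of $Y$ and $Y'$ lie in degrees of absolute value at most $cn$.
\end{proof}

\subsection{The non-zero orbits}

\begin{proposition}\label{prop-nonzero}
Let $U'=U\sqcup\DO$ be a step, and let $E$ be the complex of Proposition \ref{prop-key}.
\begin{enumerate}
\item For each constant $c_0$, the part of $H(E)$ in the internal degrees $|j|\le c_0n$ has dimension at most $q(n)$.
\item If $e\ne0$, then the fibre of $\DF Y$ at $e$ has size at most $q(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number of nilpotent orbits in $U$. These orbits are non-zero, so (2) holds for them. By Proposition \ref{prop-punctured}, $H(\Gamma^\circ(Y))$ has dimension at most $q(n)$ in the given degrees. As $\Gamma^!(X)=V\otimes\Gamma^!(\SO_\tN)$, its cohomology in these degrees has dimension at most $n^c$. So (1) follows from Proposition \ref{prop-key}(2).

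By Lemma \ref{lemma-apriori}, the fibre of $\DF Y$ at $e$ has weights of norm at most $cn$, and $H(\Gamma(Y))$ vanishes in internal degrees below $-cn$. By the same lemma and Proposition \ref{prop-key}(1), the weights of $H(E)$ in the internal degrees $|j|\le c_0n$ have norm at most $cn$. So (1), Proposition \ref{prop-key}(3) and \eqref{eq-hyp} show that for each constant $c_1$
$$
\sum_{j\le c_1n}\dim H(\Gamma(Y))_j\le c\,q(n)\,g_C(cn).
$$
This is again of the form $q(n)$. The fibre is computed by the Koszul complex $\Gamma(Y)\otimes\Lambda^\bullet\fs^\ast$ and lives in internal degrees $\le cn$. This proves (2).
\end{proof}

\subsection{The zero orbit}

The last step is $\fg=(\fg\setminus\{0\})\sqcup\{0\}$. Here $C=G$, so we have to keep track of the weights more precisely. Set
$$
n'=\frac{pn}{p-h+1}.
$$

\begin{proposition}\label{prop-zero}
We have $\|V^{[1]}\|\le q(n)\,g_G(n'+c)$.
\end{proposition}

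\begin{proof}
The module $\Sym^b\fg^\ast$ has internal degree $2b$, and its weights $\mu$ satisfy $|\mu|\le2b(h-1)$. The local cohomology of $\SO_\fg$ at $0$ is the graded dual of $\Sym\fg^\ast$, up to a fixed shift. By Lemma \ref{lemma-apriori}, the weights of $H(\Gamma(Y))$ and $H(\Gamma^!(Y'))$ in total degree $s$ therefore satisfy
$$
|\mu|\le n+(h-1)|s-t|+c.
$$
By Proposition \ref{prop-key}(1) the same holds for $H(E)$, and hence for $M^\ast\otimes H(E)$.

Fix a constant $c_1$. Let $W$ be a composition factor of $M^\ast\otimes H(E)$, of total degree $s$, that contributes to $\Sigma(H(E))$ in a total degree within $c_1$ of $t$. Lemma \ref{lemma-amplitude} gives $|s-t|\le|W|/p+c$. So
$$
|W|\le n+\frac{h-1}{p}\,|W|+c,\qquad\text{and hence}\qquad|W|\le n'+c.
$$
By Lemma \ref{lemma-apriori}, the part of $H(\Gamma(Y))$ in these total degrees has internal degrees $|j|\le cn$. So by Proposition \ref{prop-nonzero}(1), at most $q(n)$ factors $W$ are relevant. Proposition \ref{prop-key}(3) now yields
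\begin{equation}\label{eq-middle}
\sum_{|i+j-t|\le c_1}\dim H^i(\Gamma(Y))_j\le q(n)\,g_G(n'+c).
\end{equation}

There is a tilting module in $\Rep_0G$ that is projective over $G_1$ and maps onto each restricted simple module in $\Rep_0G$. For example, one can take the sum of the corresponding modules $T(2(p-1)\rho+w_0\lambda_0)$, cf.\ \cite[II.E.8--9]{J1}. We write it as $\Phi P$ with $P\in\CT$. Then
$$
\dim H^t(\Phi Y)\le c\dim\Hom_{G_1}(\Phi P,H^t(\Phi Y))=c\dim\Ext^t_{G_1}(\Phi P,\Phi Y).
$$
If we forget the action of $G$, then Theorem \ref{thm-BM} shows that $P$ is a summand of an object built from finitely many $\CE(j)[i]$. By \eqref{eq-G1}, the right hand side is therefore at most a constant times the left hand side of \eqref{eq-middle}, for a suitable $c_1$.

So $\dim H^t(\Phi X_t)\le q(n)g_G(n'+c)$ for all $t$ in our range. The second triangle in \eqref{eq-trunc} gives
$$
\dim\Phi P^t\le\dim H^t(\Phi X_t)+\dim H^{t+1}(\Phi X_{t+1}).
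$$
As $\bm(V^{[1]})=\Phi\bm(X)$, the claim follows by summing over $|t|\le cn$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm-main}
Suppose that $p>h$. Then $g_G(n)\le\exp(c(\log n)^{r+1})$. For $G=\SL_N$ the exponent can be replaced by $\lfloor N/2\rfloor+1$. The same bounds hold for $\dim T(\lambda)$ if $|\lambda|\le n$.
\end{theorem}

\begin{proof}
First assume \eqref{eq-hyp}. Let $\lambda=\lambda_0+p\lambda_1$ with $\lambda_0$ restricted and $|\lambda|\le n$. Then $|\lambda_1|\le n/p$. Steinberg's theorem and Proposition \ref{prop-zero} give
$$
\|L(\lambda)\|\le\|L(\lambda_0)\|\,\|L(\lambda_1)^{[1]}\|\le q(n)\,g_G\Bigl(\frac n{p-h+1}+c\Bigr).
$$
As $p-h+1\ge2$, we obtain $g_G(n)\le q(n)g_G(2n/3)$ for large $n$. Iterating this at most $c\log n$ times yields
$$
g_G(n)\le\exp(c(\log n)^{d+1}).
$$

The simple factors of the groups $C$ of the non-zero orbits have rank less than $r$ and Coxeter number less than $p$. By induction on the rank and \eqref{eq-factors}, the hypothesis \eqref{eq-hyp} holds with $d=r$. For $G=\SL_N$ these factors are groups $\SL_m$ with $m\le N-2$, so it holds with $d=\lfloor N/2\rfloor$. Finally, $\dim T(\lambda)\le\|L(\lambda)\|$ by Lemma \ref{lemma-amplitude}.
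\end{proof}

This proves the theorem in the introduction. For the symmetric groups it has the following consequence.

\begin{corollary}\label{cor-Specht}
Fix $N\ge2$ and a prime $p>N$, and let $m\ge2$. In characteristic $p$, the Specht module of any partition of $m$ with at most $N$ rows has length at most $\exp(c(\log m)^{\lfloor N/2\rfloor+1})$. All decomposition numbers of these modules can be computed deterministically in a time bounded by a function of the same form.
\end{corollary}

\begin{proof}
The composition factors $D^\lambda$ of such a Specht module $S^\mu$ have at most $N$ rows, and there are polynomially many such $\lambda$. We have $[S^\mu:D^\lambda]=(T(\lambda):\Delta(\mu))$ for $\SL_N$ by \cite{D,E}. So the first claim follows from Theorem \ref{thm-main}.

We can construct $T(\lambda)$ over $\mathbb F_p$ in at most $m$ rounds. In each round we tensor with a fundamental module and keep the indecomposable summand that contains the highest weight. A module is given by its weight grading and the matrices of the divided powers of the Chevalley generators. Over a fixed finite field, its decomposition into indecomposables takes deterministic polynomial time \cite{CIK}. All modules that occur have dimension within the bound of Theorem \ref{thm-main}. The multiplicities are read off from the character.
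\end{proof}

\begin{remark}\label{rem-sharp}
Let $G=\SL_2$, with positive root $\alpha$ and negative Borel subgroup $B^-$. For $b\ge1$ we have $H^i(G,\Delta(2pb-2))\cong H^{i+1}(B^-,-pb\alpha)$. The sum of these spaces is a weight space of $H^\ast(\mathbb G_a,k)$, which contains a polynomial ring with generators of weights $p\alpha,p^2\alpha,\dots$ \cite[I.4.27]{J1}. So its dimension is at least the number of partitions of $b$ into powers of $p$. (The link between such partitions and the cohomology of $\SL_2$ is well known.) The logarithm of this number is asymptotic to $(\log b)^2/(2\log p)$ by \cite{Ma}. As tilting modules are $G$-acyclic, this dimension is a lower bound for $\|\Delta(2pb-2)\|$. Hence $\log g_{\SL_2}(n)$ is of exact order $(\log n)^2$.
\end{remark}

\end{document}
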